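\documentclass{amsart}
\usepackage{amssymb,mathrsfs}
\numberwithin{equation}{subsection}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{pt}[equation]{}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\D}{\mathcal D}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathscr X}
\newcommand{\cY}{\mathscr Y}
\newcommand{\cZ}{\mathscr Z}
\newcommand{\cT}{\mathscr T}
\newcommand{\tX}{\widetilde{\mathscr X}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}

\title{The Essential Skeleton of a Non-Maximal Calabi--Yau Degeneration}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the dual complex of a non-maximal projective degeneration of strict Calabi--Yau or hyper-K\"ahler manifolds is contractible. The dimension is arbitrary, and no hypothesis is placed on the singularities of a minimal model. More generally, if the essential skeleton of a semistable degeneration of simply connected manifolds with trivial canonical bundle is rationally acyclic, then it is contractible.

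The proof goes through the mirror. We show that the theta functions of Gross and Siebert deform the Stanley--Reisner scheme of the skeleton to a normal, rationally connected variety. We then recover the skeleton as a homotopy retract of the dual complex of that second degeneration.
\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be a smooth complex curve with a marked point $0$, and let $X\to S\setminus\{0\}$ be a smooth projective family of $n$-dimensional varieties with trivial canonical bundle. The dual complexes of the snc models of $X$ all have the homotopy type of the Berkovich space of $X$ at $0$. They retract onto a common subcomplex, the essential skeleton \cite{KS,MN}, which is also the dual complex of any minimal dlt model \cite{NX}. We write $B$ for the essential skeleton after a base change that gives semistable reduction. The degeneration is \emph{maximal} if $\dim B=n$.

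For K3 surfaces, the theorem of Kulikov, Persson and Pinkham says that $B$ is a sphere in the maximal case, and a point or an interval otherwise. The basic topological problem in the subject is to extend this alternative to higher dimensions. This paper determines the homotopy type on the non-maximal side.

\subsection{The rational picture.}
The rational cohomology of $B$ is the weight zero part of the limit mixed Hodge structure, and $\pi_1(B)$ is a quotient of the fundamental group of a fiber. For strict Calabi--Yau manifolds, $B$ is therefore simply connected, with the rational homology of a sphere in the maximal case and of a point otherwise \cite{NX,KX}. Koll\'ar, Laza, Sacc\`a and Voisin \cite{KLSV} prove the hyper-K\"ahler analogue.

Hodge theory does not see torsion. Koll\'ar and Xu \cite{KX} list torsion in homology and possible singularities of the dual complex among the main obstacles to going further. The distinction matters: dual complexes attached to rational singularities are rationally acyclic but need not be contractible (see \cite{Bur}).

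\subsection{Known cases.}
For Hilbert schemes of certain type II degenerations of K3 surfaces, the dual complex is a simplex by Gulbrandsen, Halle, Hulek and Zhang \cite{GHHZ}. Brown and Mazzon \cite{BM} prove that the essential skeleton of a product of semistable degenerations is the product of the skeletons. They use this to compute $B$ for the Hilbert schemes and generalized Kummer varieties of a degenerating surface; see also \cite{HHZ}. These results rest on explicit constructions of the fibers. For families with rationally connected fibers, in contrast, de Fernex, Koll\'ar and Xu \cite{dFKX} prove contractibility in general by running a minimal model program. On a minimal Calabi--Yau degeneration that program has nothing to contract.

\subsection{Main result.}

\begin{theorem}\label{main}
Suppose that the fibers of $X$ are simply connected and that $H^i(B,\Q)=0$ for all $i>0$. Then $B$ is contractible.
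\end{theorem}

\begin{cor}\label{irreducible}
Let $X$ be a non-maximal degeneration of strict Calabi--Yau manifolds or of irreducible hyper-K\"ahler manifolds. Then its essential skeleton, its Berkovich space and the dual complex of each of its snc models are contractible. No base change is needed.
\end{cor}

Together with the product theorem of Brown and Mazzon, this reduces the homotopy classification in the simply connected case to maximal degenerations.

\begin{cor}\label{product}
Suppose that the fibers of $X$ are simply connected. After a base change, write $X$ as the product of its Beauville--Bogomolov factors. Then $B$ is homotopy equivalent to the product of the skeletons of those factors that degenerate maximally.
\end{cor}

We also show that the link of every face in the boundary of $B$ is contractible (Proposition \ref{links}). We do not prove that $B$ is a PL ball. Nor do we settle the maximal case, where the sphere conjecture of Kontsevich and Soibelman \cite[Question 7]{KX} remains.

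\subsection{A mirror variety.}
A non-maximal degeneration is expected to be mirror to a fibration \cite{DHT}, and the base of a fibration on a strict Calabi--Yau manifold is rationally connected \cite{KL}. We construct a variety that plays the role of this base, without assuming that $X$ has a mirror. The Stanley--Reisner scheme $Y_0$ of a triangulation of $B$ has the same dual complex as $X$ up to homotopy, and Gross and Siebert \cite{GS} construct a flat deformation of it. We need two facts about this deformation.

First, its general fiber is klt away from the part that corresponds to the boundary of $B$ (Theorem \ref{klt}). For this we work on an snc model that dominates many minimal models at once, and use each of them to exclude a possible log canonical center. Degenerating a mirror family to a toric variety, and compactifying it by a boundary divisor, are techniques we take from the affine case with maximal boundary treated by Keel and Yu \cite{KY}; see also \cite{KWY}. The singularities of the special fiber are studied there as well.

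Second, the general fiber is rationally connected (Theorem \ref{rc}). A non-trivial rational quotient would give a finite covering of $B$ branched only in codimension at least three. We show that such coverings come from \'etale coverings of the fibers of $X$.

\subsection{Structure of the paper.}
Section \ref{sec:skeleton} contains the birational geometry of the models of $X$. Section \ref{sec:mirror} introduces the mirror family and controls its singularities. Section \ref{sec:proof} proves Theorem \ref{main}, and Section \ref{sec:app} derives the corollaries.

\subsection{Notation.}
\begin{pt}
We shrink $S$ freely and fix a local parameter $t$ at $0$. A \emph{model} is a normal variety $\cX$, flat and projective over $S$, that restricts to $X$. Its reduced special fiber is $D_\cX$. A \emph{log Calabi--Yau pair} is a projective lc pair $(V,\Delta)$ with $K_V+\Delta\sim_\Q0$. We use \cite{BCHM} and \cite{Kol} for the minimal model program and for adjunction.
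\end{pt}

\begin{pt}
In Sections \ref{sec:skeleton}--\ref{sec:proof}, the family $X$ has simply connected fibers and a semistable snc model. There is then a nowhere vanishing $(n+1)$-form $\Omega$ on $X$ such that $a(E)=\operatorname{ord}_E\Omega+1$ is non-negative for every vertical divisor $E$ on every model, and is zero for some $E$. A model is \emph{crepant} if $a$ vanishes on all components of $D_\cX$. In that case $(\cX,D_\cX)$ is lc and $K_\cX+D_\cX\sim0$. Its lc places form a cone that does not depend on $\cX$, and $B$ is the slice $v(t)=1$. We write $B(\Z)$ for the set of integral points of the cone. We put $d=\dim B$ and assume $d\geq1$. Further base changes do not change the PL space $B$.
\end{pt}

\section{The skeleton of a crepant model}\label{sec:skeleton}

\subsection{Faces and strata.}
\begin{pt}\label{faces}
By a \emph{dlt model} we mean a $\Q$-factorial crepant model with $(\cX,D_\cX)$ dlt. Every snc or dlt model triangulates $B$, and we always arrange that the triangulation is simplicial. A minimal model program turns an snc model into a dlt model with the same triangulation.

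A face $\tau$ of a dlt model corresponds to a stratum $W_\tau$. With its reduced boundary, $W_\tau$ is a dlt log Calabi--Yau pair of index one, whose dual complex is the link of $\tau$. Near the relative interior $\tau^\circ$, the space $B$ is the product of $\tau^\circ$ with the cone of lc places of $W_\tau$.

By \cite{NX} and \cite[Theorem 2 and \S16]{KX}, the complex $B$ is connected and pure, and each face of codimension one lies in one or two maximal faces. Moreover, the reduced rational cohomology of every link vanishes below the top degree. The boundary $\partial B$ is the union of the faces of codimension one that lie in only one maximal face. A face is \emph{interior} if it is not contained in $\partial B$. We put $B^\circ=B\setminus\partial B$, and use the same notation for links.
\end{pt}

\begin{pt}\label{connected}
We recall the connectedness theorem \cite[Proposition 4.37]{Kol}. If the non-klt locus of a log Calabi--Yau pair is disconnected, then the pair is plt. It is then birational to a $\PP^1$-bundle in which the two components of that locus are sections. The same holds over a base.
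\end{pt}

\begin{lemma}\label{linking}
Let $\rho$ be an interior face of codimension one of a dlt model $\cX$, and let $Z_0,Z_\infty\subset W_\rho$ be the two minimal strata. Then $W_\rho$ has an almost holomorphic $\PP^1$-fibration with sections $Z_0,Z_\infty$, whose general fiber lies in the snc locus of $(\cX,D_\cX)$. These fibers are contracted by every morphism under which $Z_0$, $Z_\infty$ and $W_\rho$ have the same image.
\end{lemma}

\begin{proof}
The fibration and the last assertion come from (\ref{connected}). The variety $Z_0$ is canonical with trivial canonical class, so it is not uniruled. Since $W_\rho$ is klt, the fibration is almost holomorphic \cite{HM}. Its general fiber therefore avoids any given subset of codimension two.

At a point of codimension one of $W_\rho\setminus(Z_0\cup Z_\infty)$, take the index one covers of the components of $D_\cX$, as in \cite[Theorem 4.5]{NXY}. They present the pair as a diagonal quotient of an snc pair. Because $K_\cX+D_\cX$ is Cartier, the group acts trivially along the stratum. The singularity is thus the same as at the generic point of $W_\rho$, where the pair is snc.
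\end{proof}

\subsection{Coverings branched in codimension three.}

\begin{lemma}\label{involution}
Let $(Q,\Delta)$ be a log Calabi--Yau pair of index one whose cone of lc places has dimension $c\geq1$. Let $\iota$ be an involution of the pair that fixes pointwise a prime divisor not contained in $\Delta$. Then $\iota$ fixes pointwise a cone of lc places of dimension $c-1$.
\end{lemma}

\begin{proof}
The quotient pair has a boundary component with coefficient $1/2$. Consider, more generally, a dlt log Calabi--Yau pair with a dual complex of positive dimension and a boundary component $R$ with fractional coefficient. By \cite[Theorem 49]{KX}, it is crepant birational to a pair $(V,\Delta_V)$ with a morphism $q$ such that:
\begin{itemize}
\item $\Delta_V^{=1}$ is the support of a $q$-ample divisor;
\item all lc centers dominate the base;
\item the map back to the original pair is an open immersion on $V\setminus\Delta_V^{=1}$.
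\end{itemize}
The fibers of $q$ have dimension at least two. Hence the center of $R$ on $V$ either is a divisor meeting $\Delta_V^{=1}$ or lies in $\Delta_V^{=1}$. Pass to a dlt modification, extract $R$, and pass to a dlt modification again. Now $R$ meets a component of the reduced boundary, so the different on that component has a fractional coefficient.

Apply this $c-1$ times, starting from $Q/\iota$. We obtain a flag of lc places of rank $c-1$ whose residual pair has a fractional coefficient. If this valuation split in $\C(Q)$, the residual pair would be crepant birational to a stratum over $Q$, where all discrepancies are integers. So its extension to $\C(Q)$ is fixed by $\iota$. The real lc places near this flag are then fixed as well.
\end{proof}

\begin{prop}\label{covers}
Let $\Delta\subset B$ be a rational subpolyhedron of dimension at most $d-3$. Then every $\mu_m$-torsor $\varepsilon$ on $B\setminus\Delta$ is trivial. In particular, $B$ is orientable.
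\end{prop}

\begin{proof}
If $\Delta$ is empty, this holds because $B$ is simply connected. So assume $d\geq3$.

\emph{Step 1: contracting $\Delta$.} After a base change, choose a dlt model $\cX$ with reduced special fiber in which $\Delta$ is a full subcomplex. Let $D_\Delta$ be the sum of the corresponding components and let $L$ be ample. For $N\gg0$, the stable and augmented base loci of $L+ND_\Delta$ both equal $D_\Delta$. Indeed, Zariski's lemma bounds the multiples of its components that can remain in the mobile part. The ample model $\cX'$ thus contains $\cX\setminus D_\Delta$ and contracts every component of $D_\Delta$. Its special fiber $X_0'$ is reduced, Gorenstein and slc, and its components are the vertices outside $\Delta$.

The torsor $\varepsilon$ defines a torsor on $D_\cX\setminus D_\Delta$. It is constant on each component, and it is trivial only if $\varepsilon$ is. We extend it to an \'etale torsor on $X_0'$ outside codimension three. Fix a dlt modification $\mu\colon\cX^1\to\cX'$ in which $\Delta$ is a subcomplex. By (\ref{faces}), an lc place of a stratum of $\cX^1$ is a direction in which the corresponding face can be displaced inside $B$.

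\emph{Step 2: codimension one.} Let $Q$ be a normalized component of the conductor of $X_0'$, let $\iota$ be the gluing involution, and let $\xi\in X_0'$ be the image of the generic point of $Q$. The geometric fiber of $\mu$ over $\xi$ is a point or a toric chain of rational curves. It defines an edge path $\gamma$ in $B$ from the vertex carrying $Q$ to the vertex carrying $\iota(Q)$.

Take an lc place $u$ of $Q$ and extend it to a valuation $\bar u$ of $\overline{\C(\xi)}$. On each copy of $\Gm$ in the chain, the Gauss extensions of $\bar u$ form a line. They restrict to lc places of the corresponding component of $D_{\cX^1}$. These lines join the edges of $\gamma$, displaced in the direction $u$, into a path $\gamma_u$.

The cone of lc places of $Q$ has dimension $d-1$ and is connected in codimension one. Since $\dim\Delta\leq d-3$, the path $\gamma_u$ avoids $\Delta$ for all $u$ outside a polyhedral subset of codimension two. Parallel transport in $\varepsilon$ along $\gamma_u$ is therefore independent of such $u$. The path for $\iota(u)$ is the reverse of $\gamma_u$. So this transport glues the constant torsors at $\xi$.

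\emph{Step 3: codimension two.} At a non-normal point $\xi$ of codimension two, $X_0'$ has a normal crossing, a pinch point or a degenerate cusp \cite[\S4]{KSB}. At normal points and normal crossings the torsor extends.

At a pinch point, $\iota$ preserves $Q$ and fixes a divisor. By Lemma \ref{involution} we can choose $u$ fixed by $\iota$ and outside the excluded subset. Then $\gamma_u$ returns along the route by which it left. The gluing is the identity, and the torsor extends.

At a degenerate cusp, consider the dual complex of $D_{\cX^1}$ over the strict henselization at $\xi$. It is a triangulated surface. It is simply connected, because $\cX'$ is klt and so the fibers of $\mu$ have simply connected neighborhoods \cite{Tak}. The paths $\gamma$ of the double curves through $\xi$ form a loop in it.

The minimal strata over $\xi$ are generically finite over $\overline{\{\xi\}}$. Choose a general lc place $u$ of one of them, in a cone of dimension $d-2$, and extend it to $\overline{\C(\xi)}$. We displace the surface in the direction $u$:
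\begin{itemize}
\item On triangles there is nothing to add.
\item Across an edge given by a complete curve we use the line of Gauss valuations.
\item A vertex given by a complete surface is a log Calabi--Yau surface with nodal boundary over $\overline{\C(\xi)}$. It is birational to a torus with its invariant form \cite[Proposition 1.3]{GHK}. Here we use the plane of Gauss valuations, whose circle at infinity consists of the lines just used.
\item Over a double curve we use Step 2, for the place composed of the order of vanishing at $\xi$ and $u$.
\end{itemize}
The remaining vertices lie outside $\Delta$. As $u$ moves in dimension $d-2>\dim\Delta$, the displaced surface avoids $\Delta$. The gluings of Step 2 therefore compose to the identity around the cusp, and the torsor extends over $\xi$.

\emph{Step 4.} Cut $\cX'$ by general ample divisors down to a family of surfaces. The torsor is \'etale on the special surface, so it extends to the nearby surfaces. These are simply connected by the Lefschetz theorem. The special surface is reduced, so the torsor is trivial on it too. It meets every component and every double locus, and hence $\varepsilon$ is trivial.

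For the last assertion, note that $B$ is a manifold with boundary outside its faces of codimension at least three.
\end{proof}

\subsection{Charts.}
\begin{pt}
A \emph{chart} is a pair $(\cZ,O)$, where $\cZ$ is either $S$ or a crepant model, and $O\neq\emptyset$ is the interior of the set of points of $B$ with some fixed center on $\cZ$. For example, $(S,B)$ is a chart.

A \emph{toric chart} is a model $\cX'$, not necessarily crepant, with a point $\zeta$ as follows. The pair $(\cX',D_{\cX'})$ is log regular at $\zeta$, this point is the generic point of a stratum of codimension $d+1$, and $\Omega$ generates the log canonical sheaf there. The points of $B$ whose center contains $\zeta$ form the \emph{polytope} of the chart. Each maximal face of a dlt model is an example.
\end{pt}

For a vertical $\Q$-Cartier divisor $G$ on a model, we write $g(v)=v(G)$ for the associated function on the cone over $B$.

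\begin{lemma}\label{chart}
Let $(\cZ,O)$ be a chart, $\cX\to\cZ$ a dlt model, and $\tau$ a non-maximal face of $\cX$ meeting $O$. There is a chart $(\cX',O')$, with $\cX'\to\cZ$ and $\tau^\circ\subset O'$, that has the following property. On every model dominating $\cX$ and $\cX'$ there is a vertical divisor $G$ such that:
\begin{enumerate}
\item over $\cX'$, it is numerically the pullback of an ample divisor on $\cX$;
\item $g\geq0$ on $B$, and $g$ vanishes exactly on $\tau$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $L$ be ample on $\cX$ and put $W=W_\tau$. All strata of $W$ have the same image in $\cZ$, and we first work over the function field $k_0$ of that image. Let $\Gamma\sim_\Q L|_W$ be effective, with support containing the boundary of $W$. Let $F(\Gamma)$ be the field generated over $k_0$ by the functions $f$ that are regular off $\Gamma$ and satisfy $v(f)\geq0$ for all lc places $v$ of $W$. Choose $\Gamma$ so that $F(\Gamma)$ has minimal transcendence degree.

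We claim that every lc place is trivial on $F(\Gamma)$. Suppose that a divisorial lc place $v$ is not. On a dlt modification $(W',D')$ that extracts $v$ as a divisor $E_v$, write the pullback of $\Gamma$ as $E+\Gamma'$. We may arrange that $E$ has support $D'$ and that $\Gamma'$ contains no stratum. Then $F(\Gamma)$ is generated by the ratios of sections of multiples of $\Gamma'$. Hence the largest $\lambda$ for which $\Gamma'-\lambda E_v$ is pseudo-effective is positive. For small $\delta>0$,
\[
\delta(\Gamma'-\lambda E_v)\sim_{\mathbb R} K_{W'}+(D'-\delta E-\delta\lambda E_v)+\delta L ,
\]
where the boundary in parentheses is klt and $L$ is nef and big. By \cite{BCHM}, $\lambda$ is rational and $\Gamma'-\lambda E_v\sim_\Q\Gamma_1'\geq0$. Let $\Gamma_1$ be the image in $W$ of $E+\lambda E_v+\Gamma_1'$. Then $F(\Gamma_1)\subset F(\Gamma)$, and $v$ is trivial on $F(\Gamma_1)$ by maximality of $\lambda$. So this extension is transcendental, a contradiction. The claim for real lc places follows.

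A multiple of $\Gamma$ is cut out on the generic fiber by a section of a power of $L|_W$ that vanishes on the boundary. By Serre vanishing, a power of this section lifts to a section $s$ of some $L^m$ that vanishes on every component of $D_\cX$ not containing $W$. We may take its horizontal divisor $H$ to be smooth on $X$. Pass to a dlt model over $\cX$ on which $H$ contains no stratum, and let $\cX'$ be the ample model of $H$ over $\cZ$. On $\cX'$ the divisor $H$ still contains no lc center. Let $G$ be $\operatorname{div}s$ minus the pullback of $H$ from $\cX'$. Then $g(v)=v(s)$ on $B$, which gives (1) and (2) after clearing denominators.

Finally, let $f$ be regular on $\cX'\setminus H$ over an affine open set of $\cZ$ meeting the image of $W$. Then $f=s'/s^k$, and $v(f)\geq0$ for all $v\in B$ centered over that open set. So $s'$ is regular on $\cX$ there, and $f|_W\in F(\Gamma)$. By the claim, if $f$ has valuation zero at a point of $\tau^\circ$, then it has valuation zero on a neighborhood of $\tau^\circ$. Since $\cX'\setminus H$ is affine over $\cZ$, all points near $\tau^\circ$ have the same center on $\cX'$.
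\end{proof}

\begin{lemma}\label{toricchart}
In the setting of Lemma \ref{chart}, suppose that $\tau$ is interior of codimension one. Let $x\in\tau^\circ$ be rational. Then there is a toric chart $\cX'\to\cZ$ whose polytope contains $x$ in its interior.
\end{lemma}

\begin{proof}
Let $D_1,\dots,D_d$ be the components containing $W_\tau$, and let $C$ be the generic fiber of the fibration $W_\tau\dashrightarrow Z$ of Lemma \ref{linking}. For $m\gg0$ and $b_i\in\{0,1\}$, the sheaf $L^m(-\sum b_iD_i)$ has sections that vanish on $C$ only at its two boundary points. We can prescribe how the zeros are distributed between these two points. Ratios of such sections give functions $z_0,\dots,z_d$ whose leading terms along $C$ form a basis of the monomials.

Take a small rational simplex $\sigma$ around $x$, linear in the coordinates $v(z_i)$. Blow up strata so that $\sigma$ and a small neighborhood of it are unions of faces. Near the corresponding strata over $C$, each $z_i$ is a monomial times a unit, and $(z_0,\dots,z_d)$ is a smooth morphism to a toric variety. Let $T$ be the union, over the generic point of $Z$, of the strata whose faces meet the interior of $\sigma$.

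Consider generators of the monoid of monomials that are non-negative on $\sigma$, together with lifts of generators of $\C(Z)$. They define a morphism near $T$ that has $T$ as a fiber. Write them as ratios of sections of a power of $L$, and add to this linear system all sections divisible by $t^N$, for $N\gg0$. The enlarged system embeds $X$, and it has the same Stein factorization near $T$. Let $\cX'$ be the normalization of its image in $\cZ\times\PP^M$. The set $T$ is contracted in $\cZ$ by Lemma \ref{linking}. By the theorem on formal functions, $\cX'$ is log regular at the image of $T$, with polytope $\sigma$.
\end{proof}

\section{The mirror family}\label{sec:mirror}

\subsection{Theta functions.}
\begin{pt}\label{SR}
Fix an snc model $\tX$ with reduced special fiber $D$. We call its faces in $B$ \emph{fine}. Let $Y_0=\Proj\bigoplus_{p\in B(\Z)}\C\vartheta_p$, where $\deg\vartheta_p=p(t)$. The product $\vartheta_p\vartheta_q$ is $\vartheta_{p+q}$ if $p$ and $q$ lie in a common fine cone, and is zero otherwise. Thus $Y_0$ is a union of weighted projective spaces $Y_\tau$, one for each fine face $\tau$. We write $Y_\tau^\circ$ for the open orbit and $y_\tau$ for the generic point of $Y_\tau$.

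We use standard facts on such rings \cite{Sta,Ale}, together with (\ref{faces}) and the orientability of $B$. The scheme $Y_0$ is reduced, Du Bois and Cohen--Macaulay, and $H^i(Y_0,\cO)=H^i(B,\C)$. For $\tau$ interior, it is Gorenstein and slc along $Y_\tau^\circ$, and its dualizing sheaf is generated there by the invariant volume forms.
\end{pt}

\begin{pt}\label{GSring}
Let $P\subset N_1(\tX/S)$ be a sharp, finitely generated, saturated monoid that contains the effective classes. We choose it so that the finitely many nef classes used below are non-negative on it. Put $A=\C[[P]]$.

The divisor $K_{\tX}+D\sim\sum a(D_i)D_i$ is effective and supported on $D$. Under this hypothesis, and with no assumption of maximality, Gross and Siebert \cite[\S\S1.2--1.3]{GS} prove that
\[
\vartheta_{p_1}\vartheta_{p_2}=\sum_{r\in B(\Z)}\ \sum_{\beta\in P}N^\beta_{p_1p_2r}\,q^\beta\,\vartheta_r
\]
defines a commutative, associative, graded $A$-algebra $R=\bigoplus_p A\vartheta_p$. The closed fiber of $Y=\Proj R$ is $Y_0$.

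The number $N^\beta_{p_1p_2r}$ is the virtual count of punctured curves of genus zero and class $\beta$ with three special points of contact orders $p_1,p_2,-r$. The last point is required to map to a chosen point of the open stratum of $r$. The count is zero unless $(K_{\tX}+D)\cdot\beta=0$. If it is non-zero, then
\begin{equation}\label{weight}
g(p_1)+g(p_2)-g(r)=G\cdot\beta
\end{equation}
for every vertical divisor $G$. The virtual class is the virtual pullback of the fundamental class of a pure-dimensional stack \cite[\S3]{GS}. In virtual dimension zero, the count is therefore positive whenever the moduli space is finite and non-empty.
\end{pt}

\begin{pt}\label{restrict}
Suppose that $\tX$ dominates $\cZ$. The classes contracted in $\cZ$ are cut out by a nef class, so they determine a face of $P$. This gives a normal quotient $A_\cZ$ of $A$, and restrictions $R_\cZ$ and $Y_\cZ$. A curve that contributes to $R_\cZ$ is contracted to a general point of the center of $r$ on $\cZ$. Hence \emph{the center of $r$ lies in the centers of $p_1$ and $p_2$}.
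\end{pt}

Let $\tau$ be an interior fine face. Near $y_\tau$, all fibers of $Y$ are Gorenstein and slc. A \emph{center through $y_\tau$} of a family over a local domain is an lc center of its generic fiber, of dimension less than $d$, whose closure contains $y_\tau$.

\begin{lemma}\label{special}
Let $\Sigma$ be a center of $Y_\cZ$ through $y_\tau$, of dimension $j$. Near $y_\tau$, its closure $\overline\Sigma$ meets each fiber in a union of $j$-dimensional lc centers. For every local homomorphism $A_\cZ\to A'$ to a complete local domain, the pullback of $\overline\Sigma$ contains a $j$-dimensional center through $y_\tau$. If the homomorphism is injective, every center through $y_\tau$ over $A'$ arises in this way.
\end{lemma}

\begin{proof}
All these families are pulled back from a Hilbert scheme, so the usual theory applies. Over a discrete valuation ring, the total space together with its special fiber is slc, by inversion of adjunction. The first assertion then holds because an intersection of lc centers is a union of lc centers. Every point of $\overline\Sigma$ is reached by such a ring, which gives the general case. Thus $\overline\Sigma$ is equidimensional over a normal base near $y_\tau$, and so it is universally open there by Chevalley's criterion. This proves the second assertion. The third holds because lc centers are compatible with field extensions.
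\end{proof}

\subsection{The mirror of a toric chart.}
\begin{pt}
Suppose that $\tX$ dominates a toric chart $(\cX',\zeta)$ with polytope $\sigma$. The fine faces subdivide $\sigma$ and define a toroidal modification $\cX^\natural$ of a neighborhood of $\zeta$. The birational map $\tX\dashrightarrow\cX^\natural$ is log \'etale, and hence an isomorphism, at the generic point of the stratum of each fine face in $\sigma$. We say that $\tX$ is \emph{adapted} to the chart if this map is a morphism. This can be arranged by blow-ups that leave the fine triangulation unchanged.

A statement holds \emph{for $\tX$ sufficiently high} if it holds whenever $\tX$ dominates a certain finite set of models and is adapted to a certain finite set of toric charts. Such snc models exist.
\end{pt}

\begin{prop}\label{count}
Let $\tX$ be adapted to a toric chart $\cX'$, and let $r$ be a fine vertex in the interior of its polytope $\sigma$. Then the generic fiber of $Y_{\cX'}$ is smooth at every point that specializes into $\{\vartheta_r\neq0\}\subset Y_0$.
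\end{prop}

\begin{proof}
By (\ref{restrict}), the $\vartheta_p$ with $p$ outside the cone over $\sigma$ span an ideal $J$. The flat subscheme that it defines agrees with $Y_{\cX'}$ near the open set in question. The monomials of the chart have vertical divisors near every curve that contributes to $R_{\cX'}/J$. By (\ref{weight}), this ring is graded by the lattice $N$ of the chart, with pieces of rank at most one.

Take $p_1,p_2$ in the interiors of maximal fine cones containing $r$, with $p_1+p_2=kr$. We show that $\vartheta_{p_1}\vartheta_{p_2}\neq0$. This suffices. Indeed, $\vartheta_{p_1}$ then becomes a unit on the generic fiber once $\vartheta_r$ is inverted. Such $p_1$ generate $N$, so the localized ring is a Laurent polynomial ring.

Choose a general point $z$ of the component $W_r$, and compose a contributing curve with $\tX\to\cX^\natural$. The tropicalization of each monomial is balanced on the dual tree. So the slopes are $p_1,p_2,-kr$ on the three branches of the tripod joining the legs, and zero elsewhere. It follows that all components are contracted in $\cX^\natural$, except the component $C$ at the center of the tripod. This component parametrizes the orbit through $z$ of the one-parameter subgroup $p_1\bmod r$, in a toric fiber of $W_r$. The two ends of the orbit are general points of minimal strata.

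Since $z$ is general, $C$ meets the locus over which $\tX\to\cX^\natural$ is not an isomorphism only at general points of divisors in $W_r$, and it does so transversally. Let $e$ be the number of such points. At each of them, take a smooth surface germ in $\cX^\natural$ that contains the branch of $C$ and is transversal to that divisor. Its preimage in $\tX$ is an iterated blow-up at points. There $C$ meets one exceptional divisor $E$, transversally. We have $a(E)=1$, because the residue of $\Omega$ on $W_r$ has no zero or pole along that divisor. Hence $(K_{\tX}+D)\cdot C=e$.

These $e$ points are not marked. So a tree of curves is attached at each of them and maps to the exceptional curves of the surface. By stability there are no other components. Let $C'$ be a component of such a tree, carrying $\nu(C')$ nodes. If $C'$ is not contracted, every point of it that maps to a node of the special fiber of the surface is one of these nodes. The Riemann--Hurwitz formula gives
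\[
(K_{\tX}+D)\cdot C'\leq\nu(C')-2 .
\]
The inequality is strict for contracted components. The right-hand sides add up to $-1$ on each tree, and $(K_{\tX}+D)\cdot\beta=0$. So equality holds for every $C'$. Thus no $C'$ is contracted, and all nodes and ramification points lie over nodes of the fiber. In each class there are finitely many such stable maps, and each has finitely many punctured structures. The moduli spaces are therefore finite.

One of them is non-empty. Start with the punctured map from $C$ to $\cX^\natural$ defined by the monomials. Near each of the $e$ points, regard the surface germ as a family of discs over $S$, and take a semistable reduction of its blow-up. The special fiber is a log curve of genus zero that maps to $\tX$. Away from the chosen point it agrees with the given map, so the two glue. Hence some $N^\beta_{p_1,p_2,kr}$ is positive.
\end{proof}

By a \emph{toric complex} we mean a reduced union of normal projective toric varieties, glued along orbit closures and indexed by the cells of a polyhedral complex.

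\begin{cor}\label{toric}
Let $\cX$ be a dlt model and let $\tX$ be sufficiently high. Then the generic fiber of $Y_\cX$ is a toric complex indexed by the faces of $\cX$. The generic fiber over any smaller face of $P$ is a toric complex indexed by a polyhedral subdivision of that triangulation.
\end{cor}

\begin{proof}
By (\ref{restrict}) and (\ref{weight}), we have $\vartheta_p\vartheta_q=c_{pq}\vartheta_{p+q}$ if $p,q$ lie in a common cone of $\cX$, and $\vartheta_p\vartheta_q=0$ otherwise. The fibers are reduced because $Y_0$ is, and $\vartheta_p^k$ is a unit times $\vartheta_{kp}$. So their orbit closures are the toric varieties of saturated cones, which form a subdivision. This proves the second assertion.

For the first, take $\tX$ adapted to all maximal faces of $\cX$, with a triangulation that refines the barycentric subdivision. Every fine face that meets the interior of a maximal face $\sigma$ then has a vertex in that interior. By Proposition \ref{count}, all double loci of $Y_0$ inside $\sigma$ are smoothed. So $\sigma$ is not subdivided.
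\end{proof}

\subsection{Transversal slices.}
\begin{pt}\label{slice}
Take $\cX$, $\tau$, $(\cX',O')$ and $G$ as in Lemma \ref{chart}, with $j=\dim\tau\leq d-2$, and suppose that $\tX$ dominates both models. Put $A'=A_{\cX'}$, with fraction field $K'$. By (\ref{weight}), the elements $\lambda^{g(p)}\vartheta_p$ span an $A'[\lambda]$-algebra. Let $\cT$ be its Proj. The grading by powers of $\lambda$ gives a $\Gm$-action on $\cT$.

Where $\lambda\neq0$, the family $\cT$ is the constant family with fiber $Y_{\cX'}$. Over $A'[[\lambda]]$, it is also the pullback of $Y_{\cX'}$ by the injective local homomorphism
\begin{equation}\label{rescale}
A'\to A'[[\lambda]],\qquad q^\beta\mapsto\lambda^{G\cdot\beta}q^\beta .
\end{equation}
At $\lambda=0$, only the classes contracted in both $\cX$ and $\cX'$ survive. So the fiber $Y''$ at $\lambda=0$ over $K'$ is a toric complex, by Corollary \ref{toric}.

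The weights are non-negative, and the part of weight zero is spanned by the $\vartheta_p$ with $p$ in the cone over $\tau$. Choose a $j$-dimensional cell of $Y''$ inside $\tau$, with generic point $y$, and localize the part of weight zero at $y$. We obtain a non-negatively graded Cohen--Macaulay ring $\mathcal V$ whose part of degree zero is the residue field of $y$. Put
\[
\overline V=\Proj\mathcal V,\qquad E_\infty=\{\lambda=0\}_{\rm red},\qquad V=\overline V\setminus E_\infty .
\]
Then $\dim\overline V=d-j$. The divisor $E_\infty$ is ample, and it is a toric complex indexed by a subdivision of the link of $\tau$. The affine scheme $V$ is the fiber over $y$ of the projection of $Y_{\cX'}\otimes K'$ defined by the theta functions of weight zero.
\end{pt}

\subsection{Singularities of the generic fiber.}

\begin{theorem}\label{klt}
Let $(\cZ,O)$ be a chart and let $\tX$ be sufficiently high. Then $Y_\cZ$ has no center through $y_\kappa$, for any interior fine face $\kappa$ meeting $O$.
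\end{theorem}

\begin{proof}
We exclude centers of dimension $j$ by descending induction on $j\leq d-1$, for all charts at once. Each step adds finitely many requirements on $\tX$.

Fix a dlt model $\cX\to\cZ$. For each of its interior $j$-faces $\tau$ meeting $O$, make one of the following choices.
\begin{itemize}
\item If $j=d-1$, fix a rational point $x\in\tau^\circ$ and a toric chart as in Lemma \ref{toricchart}. Require that $\tX$ be adapted to it and have $x$ as a vertex.
\item If $j\leq d-2$, fix a chart $(\cX',O')$ as in Lemma \ref{chart}. Require that the induction hypothesis hold for it.
\end{itemize}
We also require that Corollary \ref{toric} hold for $\cX$.

Suppose that $\Sigma$ is a $j$-dimensional center through $y_\kappa$. Apply Lemma \ref{special} to $A_\cZ\to A_\cX$. The lc centers of a toric complex are orbit closures. So $\overline\Sigma$ contains the toric variety of one of the faces $\tau$ above. It therefore passes through $y_\kappa$ for every fine $j$-face $\kappa\subset\tau$. If $j=d-1$, choose $\kappa$ containing $x$ and specialize to the toric chart. This contradicts Proposition \ref{count}.

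Now let $j\leq d-2$, and fix such a face $\kappa$. By Lemma \ref{special}, the family $Y_{\cX'}$ has a $j$-dimensional center $\Sigma'$ through $y_\kappa$. Form the slice (\ref{slice}) for the cell containing $\kappa$. The vertex $y$ of $\Spec\mathcal V$ specializes to $y_\kappa$. So $\mathcal V/\lambda$ is Gorenstein and slc. Its dualizing module has a generator of weight zero, because this is true on $Y_0$.

A positive-dimensional lc center of $V$ would give an lc center of dimension greater than $j$ in the generic fiber of $\cT$. Its closure would contain $y$, and hence $y_\kappa$. By (\ref{rescale}) and Lemma \ref{special}, this contradicts the induction hypothesis. Thus $V$ is normal and its lc centers are isolated points. Inversion of adjunction and the weight of the generator show that each connected component of $(\overline V,E_\infty)$ is a log Calabi--Yau pair.

Near $y_\kappa$, the closure of $\Sigma'$ has special fiber $Y_\kappa$, on which the projection of (\ref{slice}) is an embedding. So $\Sigma'$ is generically finite over $y$, and it gives an isolated lc center in $V$. On the component that contains this point, the non-klt locus is disconnected and has a component of codimension at least two. This contradicts (\ref{connected}).
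\end{proof}

\section{The topology of the skeleton}\label{sec:proof}

\subsection{Links at the boundary.}
\begin{pt}\label{burke}
We use the extension of \cite{dFKX} due to Burke \cite[Theorem B and Corollary C]{Bur}. There is a functor $\D$ from complex varieties to homotopy types with the following properties.
\begin{enumerate}
\item It agrees with the dual complex on snc divisors. It sends abstract blow-up squares, in particular closed covers, to homotopy pushouts.
\item It is contractible on connected varieties of klt type.
\item Let $f\colon V'\to V$ be a dominant projective morphism of connected varieties of klt type with rationally connected general fiber. Then $\D(f^{-1}Z)\to\D(Z)$ is an equivalence for every closed $Z\subset V$.
\end{enumerate}
By (1) and (2), the functor also computes the dual complex of a reduced dlt boundary. Likewise, let $T$ be a toric complex indexed by a pseudomanifold $L$, and let $T^\circ$ be the union of the orbits of the interior cells. Cover both by orbit closures. This identifies $\D(T^\circ)\to\D(T)$ with the inclusion $L^\circ\to L$.
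\end{pt}

\begin{prop}\label{links}
The link of every face of $\partial B$, taken in $B$, is contractible. The inclusion $B^\circ\to B$ is a homotopy equivalence.
\end{prop}

\begin{proof}
The second assertion follows from the first, by removing the open faces of $\partial B$ in order of increasing dimension.

For the first, fix a dlt model and use induction on the codimension $c$ of the face $\tau\subset\partial B$. Let $L$ be its link. If $c=1$, then $L$ is a point. If $c\geq2$, the induction hypothesis shows in the same way that $L^\circ\to L$ is an equivalence. It remains to prove that this map is null-homotopic.

Form the slice (\ref{slice}) for $\tau$, with $\cZ=S$, and identify the algebraic closure of its ground field with $\C$. Apply Theorem \ref{klt} to $(\cX',O')$, and use (\ref{rescale}) and Lemma \ref{special}. We find that $\Spec\mathcal V$ is klt along the orbits of the interior cells. These include all double loci, so $\mathcal V$ is normal. Hence $\overline V$ is a normal variety, of klt type near $E_\infty^\circ$.

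By adjunction in codimension one, $(K_{\overline V}+E_\infty)|_{E_\infty}$ is minus an effective divisor whose support corresponds to $\partial L\neq\emptyset$. Therefore
\[
(K_{\overline V}+E_\infty)\cdot E_\infty^{c-1}<0 .
\]
Take a log resolution, with the reduced preimage of $E_\infty$ as boundary, and let $(V_1,E_1)$ be its minimal model over $\overline V$. Then $K_{V_1}+E_1$ is not pseudo-effective. Run its minimal model program with scaling of the pullback of $E_\infty$. This divisor is nef and big with support $E_1$, so the program ends with a Mori fiber space \cite{BCHM}.

Each extremal ray is positive on the scaling divisor, and hence on some boundary component. By \cite[Theorem 19]{dFKX}, every birational step induces a collapse of the dual complex. By \cite[Proposition 24]{KX}, the dual complex at the last step is contractible, since the boundary dominates the base. So $\D(E_1)$ is contractible. By (\ref{burke})(3), the map $\D(E_\infty^\circ)\to\D(E_\infty)$ factors through $\D(E_1)$.
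\end{proof}

\subsection{A one-parameter smoothing.}

\begin{prop}\label{smoothing}
For a suitable fine triangulation, there is a flat projective family $\cY\to T$ over a smooth pointed curve, with special fiber $Y_0$, that has the following properties.
\begin{enumerate}
\item $\cY$ is normal, and it is Gorenstein and klt along $Y_0^\circ$.
\item The general fiber $Y_s$ is a normal variety with rational singularities.
\end{enumerate}
These properties persist under finite base change.
\end{prop}

\begin{proof}
Apply Theorem \ref{klt} to $(S,B)$. Let $H$ be the normalization of the closure of the image of $\Spec A$ in the Hilbert scheme, and let $h_0\in H$ be the image of the closed point. The proof of Lemma \ref{special} applies over $H$. It shows that the closures of the lc centers of the generic fiber miss $Y_0^\circ$ over $h_0$.

Let $T$ be the normalization of a curve through $h_0$ and a general point of $H$. Along $Y_0^\circ$, the pair $(\cY,Y_0)$ is lc and has no horizontal lc center, so $\cY$ is klt there. All fibers near $Y_0$ are Cohen--Macaulay and connected. A singular locus of codimension one would specialize to a double locus of $Y_0$, and every double locus meets $Y_0^\circ$. So $\cY$ and $Y_s$ are normal. All of this survives base change.

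After a base change, take a semistable resolution $\pi\colon\widetilde\cY\to\cY$ with special fiber $\widetilde Y_0$. By Grauert--Riemenschneider vanishing, Nakayama's lemma and Kempf's criterion, it is enough to show that the trace $\pi_*\omega_{\widetilde Y_0}\to\omega_{Y_0}$ is surjective. It is surjective along $Y_0^\circ$, because $\cY$ has rational singularities there.

Both special fibers are Du Bois and Cohen--Macaulay. By \cite[\S5]{Sai}, the trace is obtained by taking the lowest Hodge piece $F_0$ of the morphism of mixed Hodge modules
\[
\mathcal H^{-d}\pi_*\mathbb D\Q_{\widetilde Y_0}\to\mathcal H^{-d}\mathbb D\Q_{Y_0}.
\]
The functor $F_0$ is exact on subquotients of these modules.

Resolve $\Q_{Y_0}$ by the sheaves $\Q_{Y_\tau}$. This gives a filtration with graded pieces $\Q_{Y_\tau}\otimes\widetilde C^{\bullet-1}(\operatorname{link}\tau)$. The pieces of the boundary faces vanish by Proposition \ref{links}. So every simple constituent of the target is the dual of $\Q_{Y_\tau}[\dim\tau]$ for an interior face $\tau$, and its lowest Hodge piece is $\omega_{Y_\tau}$. A non-zero cokernel of the trace would thus have support meeting $Y_0^\circ$. Hence the cokernel is zero.
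\end{proof}

\subsection{Rational connectedness.}

\begin{theorem}\label{rc}
If $H^i(B,\Q)=0$ for all $i>0$, then $Y_s$ is rationally connected.
\end{theorem}

\begin{proof}
Let $f\colon Y_s\dashrightarrow M$ be the maximal rationally connected fibration of a resolution, with $M$ smooth and projective. Suppose that $k=\dim M>0$. We make base changes as needed, so that the objects below are defined over $\C(T)$. The class $K_M$ is pseudo-effective \cite{GHS,BDPP}. Let $\mathcal A$ be the saturation of $f^*\omega_M$ in the sheaf of reflexive $k$-forms on $Y_s$.

\emph{Step 1: a torsor on the dual graph.} Let $\Gamma\to T$ be a general complete intersection family of curves in $\cY$. Near $\Gamma_0$, the morphism $\cY\to T$ is smooth or of the form $xy=s^a$. So the sheaf $\Omega^1_{\log}$ of relative logarithmic forms is locally free there. On each component $Y_\sigma$ it is a subsheaf of the trivial bundle of invariant forms. It is trivial on the exceptional chains of the minimal resolution $\widetilde\Gamma$ of $\Gamma$.

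Extend $\mathcal A$ to a saturated rank one subsheaf of $\Omega^k_{\log}$ on $\widetilde\Gamma$. It has degree at most zero on every component of the special fiber. Its total degree is at least $f^*K_M\cdot\Gamma_s\geq0$. So all these degrees are zero.

On a resolution of $Y_s$, the pseudo-effective class $f^*K_M$ thus has degree zero with respect to a nef and big class. Its numerical dimension is then zero, and so is that of $K_M$. By \cite[V.4.8]{Nak}, some $mK_M$ has a non-zero section. Its pullback $\eta$ is a section of $(\Omega^k)^{\otimes m}$ that is regular on every smooth model of $Y_s$. It has no zeros in codimension one on $Y_s$.

By Zariski's lemma we can multiply $\eta$ by a power of $s$ so that it is regular and nowhere zero on $\widetilde\Gamma$. It then restricts on each $Y_\sigma$ to the $m$-th power of a non-zero invariant form. The same holds on the ruled components that resolve the singularities $xy=s^a$, in the toric coordinates of an adjacent $Y_\sigma$.

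The $m$-th roots of $\eta$ define a finite cover $\cY^\sharp\to\cY$. It is a $\mu_m$-torsor near $Y_0$, outside a subset of codimension two in $Y_0$, and it is constant on each $Y_\sigma$. So it gives a $\mu_m$-torsor $\varepsilon$ on the complement in $B$ of the faces of codimension at least two.

\emph{Step 2: $\varepsilon$ extends across faces of codimension two.} For a boundary face the link is an interval, and there is nothing to prove. Let $\tau$ be interior, and work near a general point of $Y_\tau$. A minimal model $\cY^t$ of a semistable resolution over $\cY$ is crepant there. It has Gorenstein terminal singularities and a reduced dlt special fiber. We claim that $\eta$, as a logarithmic tensor on $\cY^t$, has no zeros or poles in codimension one. It has no horizontal poles.

Consider first a component of the special fiber that does not lie over $Y_\tau$. By Step 1, $\eta$ has order zero along it and restricts to $\xi^{\otimes m}$, with $\xi$ invariant in birational toric coordinates. There is an invariant form $\xi'$ such that $\xi\wedge\xi'$ generates the log canonical sheaf. Both forms are closed and have at most logarithmic poles. So $\xi$ does not vanish along a double divisor. If it vanished along another divisor $x=0$, closedness would give $\xi=x\,dx\wedge\gamma+x^2\delta$ with $\gamma,\delta$ regular. Then $\xi\wedge\xi'$ would vanish there too. So the restriction has no zeros. In particular, $\eta$ has order at most zero along each adjacent component.

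Consider next a component over $Y_\tau$ along which the order of $\eta$ is minimal among all components. Its general fiber over $Y_\tau$ is a log Calabi--Yau surface. On that surface, $\Omega^1_{\log}$ is an extension of the logarithmic cotangent sheaf by a trivial sheaf. It is semistable of degree zero, by generic semipositivity \cite{CP}. The leading term of $\eta$ is a non-zero regular section of a tensor power, so it has no zeros in codimension one. Hence all adjacent components have the same order, and no horizontal zero of $\eta$ meets this component. Since the special fiber is connected, the two cases prove the claim.

The normalized pullback of $\cY^\sharp$ to $\cY^t$ is therefore \'etale in codimension one. Transversally to $Y_\tau$, the variety $\cY^t$ is a threefold with isolated hypersurface singularities. So the cover is \'etale, by purity. The fibers of $\cY^t\to\cY$ have simply connected neighborhoods \cite{Tak}. Hence the cover splits near a general point of $Y_\tau$, and $\varepsilon$ is trivial on the link of $\tau$.

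\emph{Step 3.} By Proposition \ref{covers}, $\varepsilon$ is trivial. So $\cY^\sharp$ splits over $\Gamma_0$, hence over $\Gamma_s$, and hence over $Y_s$ by Bertini's theorem. Thus $\eta=\alpha^{\otimes m}$ for a rational $k$-form $\alpha$, which is regular on a resolution of $Y_s$. Since $Y_s$ has rational singularities, $H^k(Y_s,\cO)\neq0$. But $H^k(Y_0,\cO)=H^k(B,\C)=0$, which contradicts semicontinuity.
\end{proof}

\subsection{Contractibility.}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\pi\colon\widetilde\cY\to\cY$ be a resolution of the family of Proposition \ref{smoothing}, with special fiber $\widetilde Y_0$. Consider the commutative square
\[
\begin{array}{ccc}
\D(\pi^{-1}Y_0^\circ)&\longrightarrow&\D(\widetilde Y_0)\\
\downarrow&&\downarrow\\
\D(Y_0^\circ)&\longrightarrow&\D(Y_0).
\end{array}
\]
The left map is an equivalence by (\ref{burke})(3), because $\cY$ is klt along $Y_0^\circ$. The space $\D(\widetilde Y_0)$ is contractible by Theorem \ref{rc} and (\ref{burke})(3), applied to $\widetilde\cY\to T$. So the bottom map is null-homotopic. That map is the inclusion $B^\circ\to B$, which is an equivalence by Proposition \ref{links}. Hence $B$ is contractible.
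\end{proof}

\section{Applications}\label{sec:app}

\subsection{Irreducible fibers.}

\begin{proof}[Proof of Corollary \ref{irreducible}]
First assume semistable reduction. The space $H^i(B,\C)$ is the weight zero part of the limit mixed Hodge structure on $H^i$. It injects into $\operatorname{gr}_F^0H^i$, which has dimension $h^i(X_t,\cO)$.

For strict Calabi--Yau fibers, this leaves only $i=n$ among the positive degrees, and $H^n(B,\Q)=0$ because $d<n$. For hyper-K\"ahler fibers, a non-maximal degeneration has type I or II, and $B$ is rationally acyclic by \cite{KLSV}. In both cases Theorem \ref{main} applies. The Berkovich space and the dual complexes retract onto $B$ \cite{NX}.

In general, the Berkovich space is the quotient of the one obtained after base change by a finite cyclic group. Using an equivariant snc model, we see that it is homotopy equivalent to the quotient of a finite contractible complex by a simplicial action of that group. Such a quotient is contractible \cite{Oli}. The skeleton and the dual complexes are again deformation retracts of the Berkovich space.
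\end{proof}

\subsection{Products.}

\begin{proof}[Proof of Corollary \ref{product}]
The geometric generic fiber is a product of strict Calabi--Yau and irreducible hyper-K\"ahler varieties. After a base change, the factors are defined over $\C(S)$ and have semistable models. By the main theorem of \cite{BM}, $B$ is the product of their skeletons. The skeletons of the non-maximal factors are contractible by Corollary \ref{irreducible}.
\end{proof}

\end{document}
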